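# Mirror Principle for Orbifolds and over a Base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the mirror theorem of Lian, Liu and Yau from balloon manifolds to all projective orbifolds with a torus action, and then to orbifolds over a singular base. As an application we prove the crepant resolution conjecture, in every genus and degree, for Hilbert schemes of points on rational surfaces.

## 1. Introduction

This paper takes up the mirror principle of Lian, Liu and Yau [24][25]. The origin of the problem is explained in their papers.

Let $X$ be a projective orbifold with an action of a torus $T$. Let $\overline M_{g,n}(d,X)$ be the stack of $n$-pointed twisted stable maps of genus $g$ and degree $d$. A virtual equivariant bundle $V$ on $X$ induces a K-class $V_d$ on this stack, with fiber $H^0(C,f^*V)-H^1(C,f^*V)$. Given a multiplicative class $b$, one wants the numbers
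$$K_d=\int_{[\overline M_{0,0}(d,X)]^{vir}}b(V_d),$$
and their analogues with markings and in higher genus.

Theorems 4.5 and 4.7 of [25] treat *balloon manifolds*. These have finitely many fixed points, with pairwise independent tangent weights at each. The $K_d$ are encoded in a series $A(t)$ of rational functions of a variable $\alpha$. Its polar terms, the linking values, come from multiple covers of the finitely many invariant curves. A suitable series with the same linking values is then a mirror transform of $A(t)$.

Much has been added since. Twisted invariants were expressed through untwisted ones in [12][36]. Givental's recursion [15] was extended to toric bundles and toric stacks [6][11], and there are formulas in all genera when the one-dimensional orbits are isolated [26][18]. When these orbits move in families, multiple covers are replaced by moduli spaces of chains. For manifolds, Mustaţă and Mustaţă [27] describe these spaces by inverse limits of GIT quotients. Fan and Lee [13] characterize the genus zero theory by a recursion whose coefficients are virtual integrals over them. Explicit mirror theorems are known for special targets, such as toric and flag bundles [22][9] and symmetric powers of projective space [34].

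We evaluate these integrals for every projective $T$-orbifold and all $V,b$. Nothing is assumed about the fixed points, the orbits, the isotropy groups, or the splitting or positivity of $V$. The linking values are determined by a hypergeometric factor and the classical cohomology of a twisted inertia stack. This gives a mirror theorem whose conditions are necessary and sufficient, and a formula in all genera in terms of the fixed locus.

We then prove a mirror theorem relative to an equivariant map $X\to Z$, where $Z$ has finitely many fixed points and may be singular. It recovers the count of all rational curves from the count of those contracted by the map. Applied to the Hilbert–Chow morphism, it proves the crepant resolution conjecture, in the form of Bryan and Graber [7], for rational surfaces in all genera. The local input is the case of $\mathbb C^2$ [29][7][30][31][32]. For projective surfaces, the earlier results known to us are in genus zero. They concern contracted curves [8], two points on $\mathbb P^2$ [37], or three-point invariants of toric del Pezzo surfaces [28].

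Our main tool is a fractional version of the shift operators of [33][29][4]. The localization in the proof of Theorem 4.3 is modeled on [20, Theorem 3.14]. Iritani also observed there that shift operators are related to the Gamma class. Aganagic and Okounkov [2] earlier controlled the poles of quasimap vertex functions by classical equivariant topology.

### 1.1. Outline

In section 2 we fix conventions and explain how to cut a fixed stable map at its nodes.

In section 3 we reduce all invariants to those of the fixed locus and to certain operators $\kappa_\chi$ which count chains. For manifolds this reduction is essentially in [27][13].

In section 4 we define linking. The main results there are Theorem 4.3, which computes $\kappa_\chi$, and the mirror theorem, Theorem 4.4. Corollary 4.5 puts the latter in the form used in [25]. Theorem 4.6 treats all genera and gives a converse.

In section 5 we work out an example and restate linking by means of the Gamma class. We then prove the mirror theorem over a base (Theorem 5.3) and the crepant resolution theorem (Theorem 5.4).

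## 2. Set-up

Basic references: we follow [1][36] for orbifold Gromov–Witten theory, [16] for virtual localization, and [10, Appendix B] for Givental's cone.

A *projective $T$-orbifold* is a smooth proper Deligne–Mumford stack over $\mathbb C$ with projective coarse space, presented as the quotient of a quasi-projective $T$-variety by a linear group commuting with $T$. Cohomology has complex coefficients, and Koszul signs are suppressed. Weights are elements of $\mathfrak t^*_{\mathbb Q}$, where $\mathfrak t=\mathrm{Lie}\,T$. Put $\mathcal R=\mathbb C(\mathfrak t)$.

The fixed locus $X^T$ is the zero locus of the vector fields from $\mathfrak t$. After passing to a finite cover of $T$, we assume that $T$ acts trivially on it. By Morse theory for the moment map [21][23], $H_T^*(X)$ is free over $\mathbb C[\mathfrak t]$, injects into $H_T^*(X^T)$, and has a perfect Poincaré pairing.

Let $IX$ be the inertia stack of pairs $(x,\gamma)$ with $\gamma\in \mathrm{Aut}(x)$, and let $\iota$ invert $\gamma$. Put
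$$\mathcal F=I(X^T),\qquad \mathbf H=H^*(\mathcal F)\otimes\mathcal R\cong H_T^*(IX)\otimes_{\mathbb C[\mathfrak t]}\mathcal R .$$
The letter $F$ denotes a component of $\mathcal F$, and $\mathbf 1$ is the unit of the untwisted sector. Degrees lie in $H_2(X,\mathbb Q)$. Fix classes $H_i\in H^2_T(X,\mathbb Q)$ lifting a basis of $H^2(X,\mathbb Q)$, and an ample class $\omega$ in their span. Write $H_i(F)$ for the weight of $H_i$ on $F$.

Fix a difference $V$ of equivariant bundles. Fix a multiplicative class $b$, given on line bundles by a power series $b(y)$ with $b(0)\neq0$. We replace $y$ by $\varepsilon y$, read all formulas coefficientwise in $\varepsilon$, and drop $\varepsilon$ from the notation. The concavex bundle $V^+\oplus V^-$ of [25] corresponds to $V=V^+-V^-$. The Euler class of its induced bundle is a coefficient of the total Chern class, so it is covered.

Let $\Omega$ be $b$ of the $\gamma$-invariant part of $V$ on $IX$. Let $\phi_a,\phi^a$ be dual bases for the pairing $\int_{IX}\Omega\, a\,\iota^*c$. With $\psi_i$ the cotangent classes of the coarse curve, put
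$$\langle a_1\psi^{k_1},\dots,a_n\psi^{k_n}\rangle_{g,n,d}=\int_{[\overline M_{g,n}(d,X)]^{vir}}b(V_d)\prod_i ev_i^*(a_i)\,\psi_i^{k_i}.$$
Virtual localization writes this as a sum of *contributions* of fixed components. The contribution of stable maps into $X^T$ is denoted $\langle\cdots\rangle^{fix}$. It is a twisted invariant of $X^T$. In it the $\psi_i$ are nilpotent, so power series in $\psi$ may be inserted.

### 2.1. Cutting fixed maps

A finite cover of $T$ acts on the domain of a fixed stable map. Tangent weights always refer to the coarse curve. A node is *broken* if the weights of its two branches have nonzero sum.

**Lemma 2.1.** *Broken nodes persist in the fixed stack. Cut the maps in a fixed component at some of their broken nodes. The contribution is obtained from the contributions of the pieces by inserting*
$$\sum_a\frac{\phi_a\otimes\phi^a}{-\psi-\psi'}$$
*at each cut, and dividing by the symmetries of the cutting.*

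Proof: The smoothing parameter of a broken node has nonzero weight, so it vanishes on the fixed stack. The component is therefore a fixed component of a boundary stratum. By [1, §5] this stratum is, up to symmetries, the fiber product of the moduli of the pieces over the rigidified inertia stack $\bar IX$. Its virtual tangent complex is the sum of those of the pieces minus $T\bar IX$.

These identifications are equivariant. Taking fixed and moving parts, we find that each cut inserts the localized diagonal class of $\bar IX$. The smoothing direction of a node of order $r$ contributes $r/(-\psi-\psi')$. The factor $r$ converts dual bases for $\int_{\bar IX}$ into dual bases for $\int_{IX}$. The normalization sequence for $V$ contributes $\Omega^{-1}$. $\square$

A *chain of weight* $\chi\ne0$ is a fixed map from a chain of rational curves, nonconstant on each, such that each component has weight $\chi$ at its start and $-\chi$ at its end.

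**Lemma 2.2.** *A fixed map without broken nodes either maps into $X^T$, or is a chain of some weight $\chi$ with markings only at its two ends. If the chain runs from $F$ to $F'$, its degree satisfies*
$$H_i(F)-H_i(F')=\langle H_i,d\rangle\,\chi. \tag{2.1}$$
*An unmarked end contributes as a marked end with insertion $-\psi\mathbf 1$.*

Proof: A component on which the torus acts trivially maps into $X^T$. Any other component is rational and has at most two special points, so it is nonconstant by stability. A node joining components of the two kinds is broken. Localization on each component gives (2.1), and (2.1) for $\omega$ excludes closed cycles.

An unmarked end is a smooth point without isotropy. Near it, the map forgetting a marking is a smooth curve whose tangent class $-\psi$ has nonzero weight. Marking the end thus preserves the fixed stack and its virtual class, and multiplies the Euler class of the normal bundle by $-\psi$. $\square$

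## 3. General Projective $T$-orbifolds

*Notations:*

(i) $\mathcal H$ is the space of $\mathbf H$-valued rational functions of $\alpha$ whose finite poles are weights. We write partial fractions as
$$f=f^++f^0+\sum_{\chi\ne0}f^\chi,$$
with $f^+$ the polynomial part and $f^0,f^\chi$ the polar parts at $0,\chi$. When $\chi$ is given, elements of $\mathbf H[[\alpha-\chi]]$ are called *regular*. Polynomials in $(\alpha-\chi)^{-1}$ without constant term are called *polar*.

(ii) A *series* is a formal series in $Q^d$, $d$ effective, and in auxiliary variables. The order of a monomial is $\langle\omega,d\rangle$ plus its auxiliary degree. A series is *small* if all its terms have positive order.

(iii) For a small series $\mathbf t$ with coefficients in $\mathbf H[\alpha]$, put
$$\mathcal J(\mathbf t)=-\alpha\mathbf 1+\mathbf t(\alpha)+\sum_{n,d,a}\frac{Q^d}{n!}\,\phi^a\Big\langle\frac{\phi_a}{-\alpha-\psi},\mathbf t(\psi),\dots,\mathbf t(\psi)\Big\rangle_{0,n+1,d}.$$
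Define $\mathcal J^{fix}$ in the same way, allowing coefficients in $\mathbf H[[\alpha]]$. By the divisor equation we can write
$$A(t):=-\alpha^{-1}\Omega\,\mathcal J(H\cdot t)=e^{-H\cdot t/\alpha}\sum_d A_d\,Q^de^{d\cdot t}.$$
For manifolds and $Q=1$ this is the series $A(t)$ of [25].

(iv) We use Givental's theorem in the following form [10]. The values of $\mathcal J$ form a cone. If $\mathcal T$ is its tangent space at a point, then $\alpha\mathcal T\subset\mathcal T$, and every element of $\alpha\mathcal T$ of the form $-\alpha\mathbf 1+\text{small}$ is a value. The same holds for $\mathcal J^{fix}$.

(v) Let $\langle\ ,\ \rangle^\chi_d$ be the contribution of chains of weight $\chi$ running from the first marking to the second. On them $\psi_1+\chi$ and $\psi_2-\chi$ are nilpotent. Hence
$$\kappa_\chi r=\sum_{d,a}Q^d\phi^a\Big\langle\frac{\phi_a}{-\alpha-\psi},r(\psi)\Big\rangle^\chi_d$$
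takes regular vectors to polar vectors. By (2.1) the sum is finite, and it depends only on a finite jet of $r$. In each degree only finitely many $\chi$ contribute.

(vi) For $r$ without poles at nonzero weights, put
$$\mathcal Kr=\sum_{l\ge1}\ \sum_{\chi_1,\dots,\chi_l}\kappa_{\chi_1}\cdots\kappa_{\chi_l}r,\qquad \chi_j\neq\chi_{j+1}. \tag{3.1}$$

### 3.1. Localization on stable map moduli

**Lemma 3.1.** *The series $f=\mathcal J(\mathbf t)$ has coefficients in $\mathcal H$, and*
$$f^\chi=\kappa_\chi(f-f^\chi)\quad\text{for all }\chi\neq0. \tag{3.2}$$
*Its Laurent expansion at $\alpha=0$ is $\mathcal J^{fix}(\mathbf t+\sum_\chi f^\chi)$.*

Proof: A fixed component with tangent weight $\chi$ at the first marking contributes a polar term at $\alpha=\chi$.

Suppose $\chi\ne0$. Cut off the maximal chain of weight $\chi$ starting at this marking. If its far end is unmarked or marked, it receives the insertion $-\psi\mathbf 1+\mathbf t(\psi)=f^+(\psi)$. Otherwise the far end is a broken node, attached to a fixed map whose first marking has weight different from $\chi$. By Lemma 2.1 the insertion is then $(f-f^+-f^\chi)(\psi)$. This proves (3.2).

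Suppose $\chi=0$. Cut out the maximal connected subcurve which contains the marking and maps into $X^T$. Each of its other special points carries either $\mathbf t(\psi)$ or a fixed map beginning with a chain. The latter sum to $\sum_\chi f^\chi(\psi)$. $\square$

Since (3.2) is linear, it also holds for derivatives of $\mathcal J$. In particular it holds for
$$f_a=a(\alpha)+\sum_{d\neq0}\sum_cQ^d\phi^c\Big\langle\frac{\phi_c}{-\alpha-\psi},a(\psi)\Big\rangle_{0,2,d},\qquad a\in\mathbf H[\alpha]. \tag{3.3}$$

### 3.2. From chains to intersection numbers

**Theorem 3.2.** *Let $2g-2+n>0$ and $a_i\in\mathbf H[\alpha]$. Then $\sum_dQ^d\langle a_1(\psi),\dots,a_n(\psi)\rangle_{g,n,d}$ is a sum over connected graphs of total genus $g$, with $n$ numbered legs and any number of unnumbered tails. Each graph is weighted by $1/|\mathrm{Aut}|$. A vertex $v$ carries $\sum_dQ^d\langle\cdots\rangle^{fix}_{g_v,n_v,d}$. The $i$-th leg, a tail and an edge carry respectively*
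$$a_i+\mathcal Ka_i,\qquad \mathcal K(-\alpha\mathbf 1),\qquad \sum_a\mathcal K\Big(\frac{\phi_a}{-\alpha-\alpha'}\Big)\otimes\phi^a .$$
*These are expanded at $\alpha=\alpha'=0$, and $\alpha,\alpha'$ are replaced by the adjacent $\psi$-classes.*

Proof: A fixed map with no component mapping into $X^T$ has $2g-2+n\le0$. So such components exist, and we take their maximal connected unions as vertices. The rest of the curve consists of strings of chains joined at broken nodes. Two consecutive chains meet at a broken node exactly when their weights differ. By Lemma 2.1 the strings sum to (3.1).

A string starts at a vertex. It ends at a marking, an unmarked point or a vertex, and this gives the three insertions. Edges and tails are small, so only finitely many graphs contribute in each order. $\square$

It remains to find the operators $\kappa_\chi$.

## 4. Linking

Fix a weight $\chi\neq0$. Choose $s\in\mathfrak t_{\mathbb Q}$ with $\chi(s)=1$, and with $w(s)\ne0$ for every normal weight $w$ of $X^T$. Let $X_s$ be the twisted inertia stack
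$$X_s=\{(x,\gamma)\ :\ \gamma:\ e^{2\pi is}\cdot x\xrightarrow{\ \sim\ }x\}.$$
It is a projective $T$-orbifold with fixed locus $\mathcal F$. For a manifold it is the fixed locus of the finite order element $e^{2\pi is}$.

Let $\sigma_s$ be the substitution $w\mapsto w-w(s)\alpha$ on equivariant parameters. Put $\mathcal O=\mathcal R[[\alpha-\chi]]$ and
$$\mathcal A_s=\mathcal O\cdot\sigma_s\big(H_T^*(X_s)|_{\mathcal F}\big)\subset\mathbf H[[\alpha-\chi]].$$
The map $\sigma_s:\mathbb C[\mathfrak t]\to\mathcal O$ is flat, so $\mathcal A_s=H_T^*(X_s)\otimes\mathcal O$. By Poincaré duality, $\mathcal A_s$ is a self-dual lattice in $\mathbf H((\alpha-\chi))$ for the pairing
$$(h,h')_s=\sum_F\int_F\frac{hh'}{\sigma_se_T(N_{F/X_s})}.$$

On $F$, an equivariant Chern root $x$ of a bundle has a weight $w$ and a $\gamma$-eigenvalue $e^{2\pi i\theta}$, with $0\le\theta<1$. A root of $TX$ is tangent to $X_s$ exactly when $w(s)+\theta\in\mathbb Z$. For a function $\varphi$, define the finite product
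$$[\varphi(x)]_s=\frac{\prod_{k\le w(s)}\varphi(x-k\alpha)}{\prod_{k\le0}\varphi(x-k\alpha)},\qquad k\in\mathbb Z-\theta.$$
Letting $x$ and $y$ run over the roots of $TX$ and $V$, put
$$G_s=\frac{\prod_x[x]_s}{\prod_y[b(y)]_s},\qquad \Lambda_\chi=G_s^{-1}\mathcal A_s .$$
Finally, define $d_F$ by $\langle H_i,d_F\rangle=H_i(F)(s)$. Call $\langle\omega,d_F\rangle$ the *height* of $F$. Let $Q^{\mathbf d}$ be the operator which multiplies the component on $F$ by $Q^{d_F}$.

**Definition 4.1.** *A series $f$ with coefficients in $\mathcal H$ is linked if, for every $\chi\ne0$, all coefficients of $Q^{-\mathbf d}f$ lie in $\Lambda_\chi$.*

This involves only the classical topology of the action. We will see that it does not depend on the choices of $s$. For a balloon $pq$ with weight $\delta\chi$ at $p$, it says that $G_sQ^{-\mathbf d}f$ is regular at $\alpha=\chi$ and takes equal values at $p$ and $q$. In [25] linking is imposed only in the degrees $\delta[pq]$. We impose it in all degrees, as in [15].

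**Lemma 4.2.** *$\Lambda_\chi$ contains no nonzero polar vector.*

Proof: Let $N_F^+\subset N_{F/X_s}$ be the sum of the weight spaces with $w(s)>0$. A factor $x-k\alpha$ fails to be a unit at $\alpha=\chi$ only if $w=k\chi$, which forces $k=w(s)$. The factor with $k=w(s)$ occurs in $[x]_s$ exactly when $x$ is a root of $N_F^+$, and it is then in the numerator. Hence $G_s|_F$ is a unit times $\sigma_se_T(N_F^+)$.

The heights are the critical values of a moment map for $s$ on $X_s$, and $N_F^+$ is the descending normal bundle. By equivariant perfection [21][23], a class in $H_T^*(X_s)$ which vanishes on all components lower than $F$ restricts on $F$ to a multiple of $e_T(N_F^+)$. By flatness, the corresponding statement holds in $\mathcal A_s$. So the lowest nonzero component of a vector in $\Lambda_\chi$ is regular. $\square$

### 4.1. Linking values

By (2.1), a chain of weight $\chi$ from $F$ to $F'$ has degree $d_F-d_{F'}$. Therefore
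$$\kappa_\chi=Q^{\mathbf d}\,\bar\kappa_\chi\,Q^{-\mathbf d},\qquad \bar\kappa_\chi=\kappa_\chi|_{Q=1}. \tag{4.1}$$

**Theorem 4.3.** *For every projective $T$-orbifold and all $V,b,\chi$,*
$$\Lambda_\chi=\{\,r+\bar\kappa_\chi r\ :\ r\text{ regular}\,\}.$$
*Thus $\bar\kappa_\chi r$ is the unique polar vector $p$ with $G_s(r+p)\in\mathcal A_s$. A series is linked if and only if it satisfies (3.2).*

Proof: *Step 1: a bundle over an orbifold line.* Choose an integer $l\ge2$ such that $\nu=ls$ is a cocharacter. Let $\mu_l$ act on $X\times\mathbb C_v$ by $\zeta(x,v)=(\nu(\zeta)^{-1}x,\zeta v)$. Glue the quotient stack to $X\times\mathbb C_\xi$ by
$$(x,v)\mapsto(\nu(v)x,\ \xi=v^{-l}).$$
The result is a projective orbifold $\mathcal E$, fibered over a line with one orbifold point. Its fibers at $\xi=0$ and $\xi=\infty$ are $X$ and $X_\infty=[X/\mu_l]$.

Scaling $v$, while fixing the $X$-coordinate in $X\times\mathbb C_\xi$, gives a $\mathbb C^\times$-action commuting with $T$. Let $-\alpha$ be the tangent weight of the base at $0$. Then $T\times\mathbb C^\times$ acts on the fiber $X$ through $T$, and on $X_\infty$ through the homomorphism inducing $\sigma_s$. The bundle $V$ and the classes $H_i$ extend to $\mathcal E$. The part of $IX_\infty$ over $e^{2\pi i/l}$ is $[X_{-s}/\mu_l]$. By inversion we identify its cohomology with that of $X_s$.

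Take $a\in H_T^*(IX)[\alpha]$ and $c\in H_T^*(X_s)$. Consider two-pointed genus zero maps to $\mathcal E$, of degree one over the coarse base and with $H_i$-degrees $\langle H_i,d\rangle$. Let $I_d$ be their twisted invariant with two insertions: $a(\psi)$, pushed forward from the fiber at $0$, and $c$. The moduli stack is proper, so
$$I_d\in\mathbb C[\mathfrak t][\alpha]\subset\mathcal O .$$

*Step 2: localization.* A contributing fixed map has a main component over the base. It may also have a $T$-fixed bubble in the fiber at $0$, carrying the first marking, and one in $X_\infty$, carrying the second. The nodes joining the bubbles to the main component are broken.

Over $\xi\ne0,\infty$, the main component is a locally constant map to $X^T$. Such a map is a point $x$ together with a monodromy $\gamma\in\mathrm{Aut}(x)$, and it extends uniquely to a representable map from a twisted line. So the moduli stack of main components is $\mathcal F$. Evaluation at $0$ and at $\infty$ gives the inclusions of $\mathcal F$ in $IX$ and in $X_s$. On $F$, the $H_i$-degree of the main component is
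$$\frac{H_i(F)-\sigma_sH_i(F)}{-\alpha}=-\langle H_i,d_F\rangle .$$

Consider a line with root $x$, weight $w$ and age $\theta$. Over the main component it has local sections $\xi^{-k}e$, where $e$ is a flat multivalued frame and $k\in\mathbb Z-\theta$. Such a section has root $x-k\alpha$. It extends over $0$ when $k\le0$, and over $\infty$ when $k\ge w(s)$. Thus $H^0-H^1$ has the roots
$$\{x-k\alpha:\ k\le0\}-\{x-k\alpha:\ k<w(s)\}.$$
For $TX$, the fixed part of this is $TF$, with no obstruction. The moving part and the twist by $b$ contribute
$$G_s\cdot\sigma_s\big(\Omega_s/e_T(N_{F/X_s})\big).$$
Here $\Omega_s$ is $b$ of the invariant part of $V$ on $X_s$. The second factor accounts for the terms with $k=w(s)$.

The tangent bundle of the base has the sections $\xi\partial_\xi$ and $\partial_\xi$. The first cancels the automorphism of the main component. The second has weight $-\alpha$, and cancels the factor $-\alpha$ from pushing forward $a$. On a bubble at $0$ this bundle is trivial, and its section cancels against the node. On a bubble at $\infty$ it is a torsion line bundle with ages $1/l$ and $1-1/l$ at the two special points. It has no sections there, and so no cohomology by Riemann–Roch.

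By Lemma 2.1, the bubbles at $0$ sum to the series $f_a$ of (3.3). Its term $a(\alpha)$ comes from maps with no bubble at $0$, on which $\psi_1=\alpha$. Likewise, the bubbles at $\infty$ sum to $\sigma_s\sum_ec_eQ^e$. Here $\sum_ec_eQ^e$ is the series (3.3) for the target $X_\infty$ and the class $c_0=c$, with $\alpha$ replaced by $-\alpha$.

Let $h_d$ be the coefficient of $Q^d$ in $G_sQ^{-\mathbf d}f_a$. We have shown that
$$I_d=\sum_e\big(h_{d-e},\ \sigma_s(\Omega_sc_e)\big)_s. \tag{4.2}$$

*Step 3: $h_d$ lies in $\mathcal A_s$.* Expanded in $\alpha^{-1}$, the class $c_e$ has coefficients in $H_T^*(X_s)$, because $X_\infty$ is proper. By localization it is rational in $\alpha$, with a denominator $P=\prod_j(\alpha-\chi_j)$ for some weights $\chi_j$. Hence $Pc_e\in H_T^*(X_s)[\alpha]$.

At $\alpha=\chi$, the factor $\sigma_s(\alpha-\chi_j)$ becomes $\chi-\chi_j+\chi_j(s)\chi$. This weight takes the value $1$ on $s$, so it is nonzero. Thus $\sigma_sP$ is a unit of $\mathcal O$, and $\sigma_s(\Omega_sc_e)\in\mathcal A_s$.

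Now use induction on $\langle\omega,d\rangle$. In (4.2) the left side and all terms with $e\neq0$ lie in $\mathcal O$. So $(h_d,\sigma_s(\Omega_sc))_s\in\mathcal O$ for every $c$. Since $\Omega_s$ is invertible and $\mathcal A_s$ is self-dual, $h_d\in\mathcal A_s$. By linearity this holds for all $a\in\mathbf H[\alpha]$.

*Step 4: conclusion.* Call a regular vector $r$ *good* if $r+\bar\kappa_\chi r\in\Lambda_\chi$. Good vectors form a linear space. It contains all multiples of a high power of $\alpha-\chi$. By (3.2), (4.1) and Step 3, it contains the regular part of every coefficient of $Q^{-\mathbf d}f_a$.

Take $a$ supported on $F$. The coefficient of $Q^{-d_F}$ is then $a$ plus a vector supported on components higher than $F$. By descending induction on height, $a$ is good. So all regular vectors are good. The opposite inclusion follows from Lemma 4.2. $\square$

### 4.2. From linking to the mirror theorem

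**Theorem 4.4.** *Let $B=-\alpha\mathbf 1+\text{small}$ be a series with coefficients in $\mathcal H$. Then $B=\mathcal J(B^++\alpha\mathbf 1)$ if and only if*

*(i) $B$ is linked, and*

*(ii) the Laurent expansion of $B$ at $\alpha=0$ is a value of $\mathcal J^{fix}$.*

Proof: Necessity follows from Lemma 3.1 and Theorem 4.3.

Conversely, put $f=\mathcal J(B^++\alpha\mathbf 1)$, so that $f^+=B^+$. Suppose that $f$ and $B$ agree in orders below $N$. Both satisfy (3.2), and $\kappa_\chi$ raises the order, so $f^\chi$ and $B^\chi$ agree in order $N$. A value of $\mathcal J^{fix}$ is determined by its part regular at $0$. Hence $f^0$ and $B^0$ also agree in order $N$. $\square$

**Corollary 4.5.** *Let $B(t)=e^{-H\cdot t/\alpha}\sum B_dQ^de^{d\cdot t}$ with $B_0=\Omega\mathbf 1$. Suppose that $-\alpha\Omega^{-1}B(0)$ satisfies (i) and (ii), and that*
$$\Omega^{-1}B(0)=\big(C+(C'+C''\cdot H)\alpha^{-1}\big)\mathbf 1+O(\alpha^{-2})$$
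*for scalar series $C,C',C''_i$. Evaluate these at $Qe^t$, and put $f=-\alpha\log C-C'/C$ and $g=-C''/C$. Then*
$$A(t+g)=e^{f/\alpha}B(t).$$

Proof: The values of $\mathcal J$ form a cone, so
$$-\alpha\,\Omega^{-1}B(0)/C=\mathcal J\big(-(C'+C''\cdot H)/C\big).$$
Apply the string and divisor equations, and replace $Q$ by $Qe^t$. $\square$

For a manifold with $X^T$ finite, the cone of $\mathcal J^{fix}$ is a product of cones of a point. Condition (ii) then says that $\alpha\log(\Omega^{-1}B(0))|_p$ is regular at $\alpha=0$ for each fixed point $p$.

This holds for the Euler series of [25] when the $H_i$ separate the fixed points, as is assumed there. Indeed, localize the defining integral of an Euler series. The functions $e^{H(p)\cdot\zeta}$ are independent over polynomials in $\zeta$, so the term of each $p$ is regular at $\alpha=0$. Now take its logarithmic derivative at $\zeta=0$.

**Theorem 4.6.** *Theorems 3.2 and 4.3 compute the twisted invariants of $X$ with $2g-2+n>0$ from*

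*(a) the invariants $\langle\cdots\rangle^{fix}$,*

*(b) the restrictions of $TX$, $V$ and the $H_i$ to $\mathcal F$, and*

*(c) the rings $\mathcal A_s$.*

*Conversely, (b) and the two-point genus zero invariants determine (c).*

Proof: Only the converse needs proof. The two-point invariants determine each $f_a$. Equation (3.2) reads $f_a^\chi=\kappa_\chi(a+\text{small})$. By induction on order, this determines $\kappa_\chi$ on all polynomials $a$, hence on all regular vectors. Theorem 4.3 then gives $\mathcal A_s=G_s\Lambda_\chi$. $\square$

## 5. Applications and Generalizations

### 5.1. An example

Let $X$ be the Mukai–Umemura threefold, and let $V=0$. The automorphism group $PGL_2$ has rank one, so $X$ is not a balloon manifold. In units of the equivariant parameter $\lambda$, the fixed points $p_1,\dots,p_4$ have tangent weights
$$(1,2,3),\quad(1,-1,5),\quad(1,-1,-5),\quad(-1,-2,-3).$$
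The ring $H_T^*(X)$ is generated by $H=c_1(X)$, with weights $6,5,-5,-6$.

By (2.1), a chain of degree at most two from $p_1$ ends at $p_2$ and has $\chi=\lambda$ or $\lambda/2$. A chain of degree one from $p_2$ ends at $p_1$ and has $\chi=-\lambda$. In each case $X_s=X$.

An element of $\mathcal A_s$ vanishing at $p_3,p_4$ is a multiple of $\sigma_s((H+5\lambda)(H+6\lambda))$. Its terms in $(\alpha-\chi)^2$ at $p_1,p_2$ are therefore in the ratio $132:110$. Any element has equal constant terms at $p_1,p_2$. With $\lambda=1$, Theorem 4.3 gives the residues $12$, $-252$ and $-10$ for the three kinds of chains. Condition (ii) and the bound $A_d=O(\alpha^{-2})$ now give
$$A_1|_{p_1}=\frac{12}{\alpha(\alpha-1)},\qquad A_1|_{p_2}=\frac{10}{\alpha(\alpha+1)},$$
$$A_2|_{p_1}=\frac{72}{\alpha^2}+\frac{192}{\alpha}+\frac{60}{\alpha-1}-\frac{252}{\alpha-\frac12}.$$
So $A_1=2H\alpha^{-2}+\cdots$ and $A_2=6\alpha^{-2}+\cdots$. These are the classical numbers for a general prime Fano threefold of degree $22$: its lines sweep out a divisor of class $2H$, and six conics pass through a general point.

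### 5.2. The Gamma class

In this subsection $V=0$ and $X=[U/W]$. Here $U$ is a projective $T$-manifold with finitely many fixed points, and $W$ is a finite group commuting with $T$. We specialize the equivariant parameters to a point $\lambda\in\mathfrak t$ whose coordinates are algebraically independent over $\mathbb Q$. This loses nothing, since our series are defined over $\mathbb Q(\mathfrak t)$.

Put $z=-\alpha$. For $E$ in the topological K-group $K_T(X)$, define
$$\widehat\Gamma(E)=\prod_xz^{x/z-\theta(x)}\,\Gamma\big(1-\theta(x)+x/z\big)\cdot\sum_ye^{2\pi i(y/z-\theta(y))},$$
where $x$ and $y$ run over the roots of $TX$ and $E$. Up to the factor $z^{\dim X/2}$, this is the equivariant form of Iritani's integral structure [19].

**Lemma 5.1.** *For every $\chi\ne0$, the Laurent expansions of the $\widehat\Gamma(E)$ at $\alpha=\chi$ span $\Lambda_\chi$ over $\mathbb C[[\alpha-\chi]]$.*

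Proof: For a root $x$, put $x'=\sigma_sx$ and let $\theta'$ be the fractional part of $w(s)+\theta$. The functional equation of $\Gamma$ gives
$$[x]_s\,z^{x/z-\theta}\,\Gamma(1-\theta+x/z)=z^{x'/z-\theta'}\,\Gamma(1-\theta'+x'/z). \tag{5.1}$$
Also $e^{2\pi i(y/z-\theta)}=e^{2\pi i(y'/z-\theta')}$.

Let $Y\subset X_s$ be the fixed locus of the subtorus with Lie algebra $\ker\chi$. By the localization theorem, $\mathcal A_s$ is unchanged if $X_s$ is replaced by $Y$. On $Y$, equivariant bundles split globally according to $\theta'$ and $w|_{\ker\chi}$. At $\alpha=\chi$ the number $x'/z$ depends only on $w|_{\ker\chi}$, and it is zero or irrational. So the product of the right sides of (5.1) is a unit of $\mathcal A_s$.

The remaining factor $\sum_ye^{2\pi i(y'/z-\theta')}$ is, up to rescaling degrees, the equivariant Chern character of $E$ at the element $e^{-2\pi i\lambda/\chi(\lambda)}\in T$. The twisted inertia stack of this element is identified with $Y$ by inversion. The Chern character identifies the completion of $K_T(X)\otimes\mathbb C$ at this element with the completion of $H_T^*(Y)$. This is [14, Theorem 3.9] for the maximal compact subgroup of $T\times W$. So these factors span $\mathcal A_s$. $\square$

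### 5.3. Mirror principle over a base

Let $X,V,b$ be arbitrary again. Let $X\to Z$ be an equivariant map to a projective $T$-variety with finitely many fixed points, possibly singular. Let $L$ be the pullback of an equivariant ample line bundle. A degree is *vertical* if $\langle L,d\rangle=0$. A superscript $v$ denotes the vertical part of a series.

For a formal point $\tau\in\mathbf H$, define the operator $M(\tau)$ by $M(\tau)a=\partial_a\mathcal J(\tau)$. The string equation gives $\mathcal J(\tau)=-\alpha M(\tau)\mathbf 1$.

**Lemma 5.2.** *For each $\chi\neq0$, the module $M^v(\tau)^{-1}Q^{\mathbf d}\Lambda_\chi$, taken over formal series, is the graph of an operator $\tilde\kappa_\chi$ from regular to polar vectors. This operator has no vertical terms. In bounded $L$-degree it vanishes for all but finitely many $\chi$.*

Proof: By Theorem 4.3, the module is the image of the regular vectors under $\Theta=(M^v)^{-1}(1+\kappa_\chi)$. Since $\Theta=1+\text{small}$, this image is the graph of $\tilde\kappa_\chi=\Theta^{pol}(\Theta^{reg})^{-1}$.

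The columns of $M$ are linked, and $\Lambda_\chi$ is an $\mathcal O$-module. So $Mr$ lies in the graph of $\kappa_\chi$ for every regular $r$. Taking vertical parts, $M^vr$ lies in the graph of $\kappa_\chi^v$. This says that $\tilde\kappa^v_\chi=0$.

Consequently $\tilde\kappa_\chi$ vanishes up to $L$-degree $N$ unless $\kappa_\chi$ has a term of $L$-degree $j$ with $0<j\le N$. By (2.1) we then have $\chi=(L(F)-L(F'))/j$, which leaves finitely many possibilities. $\square$

Define $\widetilde{\mathcal K}$ from the $\tilde\kappa_\chi$ by (3.1), and put
$$p(\tau)=\mathbf 1+\widetilde{\mathcal K}\mathbf 1,\qquad \hat\tau=\tau-\lim_{\alpha\to\infty}\alpha\,\widetilde{\mathcal K}\mathbf 1 .$$

**Theorem 5.3.** *The change of variables $\tau\mapsto\hat\tau$ is invertible, and*
$$\mathcal J(\hat\tau)=-\alpha\,M^v(\tau)\,p(\tau).$$

Proof: Invertibility holds because $\hat\tau-\tau$ has no vertical terms. We apply Theorem 4.4 to the right side, whose polynomial part is $-\alpha\mathbf 1+\hat\tau$.

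By construction $p^\chi=\tilde\kappa_\chi(p-p^\chi)$. So $M^vp$ is linked, and hence so is $-\alpha M^vp$.

All curves in $X^T$ are vertical. By the vertical part of Lemma 3.1, the expansion of $-\alpha M^v(\tau)\mathbf 1$ at $\alpha=0$ is a value of $\mathcal J^{fix}$. Its derivatives $M^va$ lie in the tangent space $\mathcal T$ at this value. Since $p$ is regular at $0$, we have $M^vp\in\mathcal T$. So $-\alpha M^vp\in\alpha\mathcal T$ is again a value of $\mathcal J^{fix}$. $\square$

In each $L$-degree, $p$ is a finite expression in the $\tilde\kappa_\chi$, with all vertical degrees already summed. This is what allows analytic continuation in the vertical variables.

### 5.4. Hilbert schemes of points

Let $S$ be a smooth projective toric surface with torus $T$. Let $n\geq2$ and $V=0$, and consider
$$X=\mathrm{Hilb}^n(S)\longrightarrow Z=S^n/\mathfrak S_n\longleftarrow X'=[S^n/\mathfrak S_n].$$
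Both $X$ and $X'$ have families of one-dimensional orbits.

A degree on $X'$ is a class $\beta\in H_2(S)$. A degree on $X$ is a pair $(\beta,k)$, where $k$ is the degree of $D=c_1(\mathcal O_S^{[n]})$. We write its Novikov monomial as $Q^\beta q^k$. Let $I$ be the unit of the sector of transpositions in $IX'$.

Let $\mathfrak a_{-k}$ be Nakajima's operators, normalized as in [29]. For a partition $\mu$ of $n$ of length $\ell$, put
$$\mathsf C\Big(\prod_j\frac{\mathfrak a_{-\mu_j}(c_j)}{\mu_j}\,|0\rangle\Big)=(-i)^{\ell-n}\sum_{\rho\in\mathrm{Aut}\,\mu}c_{\rho(1)}\otimes\cdots\otimes c_{\rho(\ell)},$$
a class on the sector of cycle type $\mu$. This defines an isomorphism $\mathsf C:H_T^*(X)\to H_T^*(IX')$.

**Theorem 5.4.** *Let $2g-2+m>0$, $\beta\in H_2(S)$ and $a_1,\dots,a_m\in H_T^*(X)$. The Laurent series*
$$\sum_k\langle a_1,\dots,a_m\rangle^X_{g,m,(\beta,k)}\,q^k$$
*converges for small $q\ne0$ and continues meromorphically along the segment $[-1,0]$. Under $q=-e^{iu}$, its expansion at $u=0$ is*
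$$\sum_k\frac{u^k}{k!}\,\langle\mathsf Ca_1,\dots,\mathsf Ca_m,I,\dots,I\rangle^{X'}_{g,m+k,\beta}.$$
*The same holds for the Gromov–Witten classes on $\overline M_{g,m}$. These statements hold non-equivariantly for every smooth projective rational surface.*

We specialize the equivariant parameters as in section 5.2. On $X'$ we always replace $\tau$ by $uI+\tau$. Iritani's flat sections for the two vertical theories are
$$\Psi_E=M^v(0)^{-1}q^{D/\alpha}\,\widehat\Gamma(E)\ \text{ on }X,\qquad \Psi'_E=M^v(0)^{-1}\,\widehat\Gamma(E)\ \text{ on }X'.$$
Let $\mathrm{FM}:K_T(X)\to K_T(X')$ be the isomorphism induced by the derived equivalence of Bridgeland–King–Reid and Haiman [5][17]. It exists for any smooth surface, and its kernel is supported on $X\times_ZX'$.

We use two published results for $S=\mathbb C^2$, where all curves are vertical.

(L1) [29][7][31] The cohomological field theory of $X$ is rational in $q$. Quantum multiplication by $D$ is holomorphic for $|q|<1$ and at $q=-1$. Under $q=-e^{iu}$, the map $\mathsf C$ identifies this theory with that of $X'$ shifted by $uI$.

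(L2) [32], based on [30]. For a suitable branch of $\log q$, the continuation of $\mathsf C\Psi_E$ along the segment is $\Psi'_{\mathrm{FM}(E)}$.

Proof of Theorem 5.4: Let $\mathcal M$ be the field of germs of meromorphic functions along $[-1,0]$. It embeds in $\mathbb C((q))$ and in $\mathbb C((u))$. We say that series in $Q,\tau$ for $X$ and $X'$ *match* if, under $\mathsf C$, they are the two expansions of one series over $\mathcal M$.

*Step 1: the vertical theories.* A fixed point of $Z$ is a cycle $\sum n_jx_j$ with $x_j\in S^T$. Over its formal neighborhood, $X$ and $X'$ are equivariantly modeled on
$$\prod_j\mathrm{Hilb}^{n_j}(\mathbb C^2)\quad\text{and}\quad\prod_j[\mathbb C^{2n_j}/\mathfrak S_{n_j}].$$
By localization and the product formula [3], each vertical theory is a direct sum over $Z^T$ of tensor products of local theories.

The classes $D$ and $I$ are sums of their local counterparts. Shifting a tensor product of theories by such a sum shifts each factor. After localization, $\mathsf C$, $\widehat\Gamma$ and $\mathrm{FM}$ are also sums of tensor products. So is $M^v(0)$, being the normalized solution of the quantum differential equation in $q$ or $u$. Therefore (L1) and (L2) hold for the vertical theories of $X$ and $X'$.

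Put $N(\tau)=M^v(0)^{-1}M^v(\tau)$. It is determined by the equations $-\alpha\partial_aN=N\,(a\star^v_\tau)$ and $N(0)=1$. So its coefficients are polynomials in $\alpha^{-1}$, and the two series $N$ match.

*Step 2: the operators $\tilde\kappa_\chi$ match.* Take for the $H_i$ classes pulled back from $Z$, together with $D$ on $X$. The $H_2(S)$-part of $d_F$ then depends only on the image of $F$ in $Z$. It is the same for $X$ and $X'$, and the corresponding factor of $Q^{\mathbf d}$ commutes with $M^v$. So $Q$ enters both operators $\tilde\kappa_\chi$ through the same conjugation, and we may put $Q=1$.

The Laurent coefficients of $M^v(0)^{\pm1}$ at $\alpha=\chi$ converge near $q=0$, respectively $u=0$. Indeed, the series solution of the quantum differential equation converges uniformly for $\alpha$ on a small circle about $\chi$, and Cauchy's formula applies. The pole orders at $\chi$ are bounded, by (3.2) and the unitarity relation $M^v(-\alpha)^*M^v(\alpha)=1$.

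The graph of $\tilde\kappa_\chi$ therefore lies between $(\alpha-\chi)^{j}\mathbf H[[\alpha-\chi]]$ and $(\alpha-\chi)^{-j}\mathbf H[[\alpha-\chi]]$ for some $j$. So $\tilde\kappa_\chi$ is a finite matrix. Its entries are ratios of minors formed from any spanning set of the graph, with denominators nonzero at $\tau=0$. The spanning set given by Lemma 5.2 shows that these entries converge near $q=0$, respectively $u=0$, in each order in $\tau$.

On $X$ we have
$$q^{D/\alpha}|_F=q^{D(F)(s)}\,q^{\sigma_sD/\alpha},$$
and for $q\neq0$ the last factor is a unit of $\mathcal A_s$. By Lemma 5.1, the graph for $X$ is thus spanned by the vectors $N(\tau)^{-1}\Psi_E$ with $E\in K_T(X)$. The graph for $X'$ is spanned by the vectors $N(\tau)^{-1}\Psi'_E$ with $E\in K_T(X')$. By Step 1 and the bijectivity of $\mathrm{FM}$, the first spanning set continues along the segment to the second. Hence the operators $\tilde\kappa_\chi$ match.

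*Step 3: genus zero.* By Lemma 5.2, each $Q^\beta$-coefficient of $p(\tau)$ is a finite sum of compositions of the $\tilde\kappa_\chi$. So $p$ and $\hat\tau$ match. Theorem 5.3 gives
$$M^v(0)^{-1}\mathcal J(\hat\tau)=-\alpha N(\tau)p(\tau).$$
Inverting $\tau\mapsto\hat\tau$, we see that the series $M^v(0)^{-1}\mathcal J(\tau)$ match. They determine the big quantum products through the equations $-\alpha\partial_a\partial_c\mathcal J=\partial_{a\star c}\mathcal J$. So the big quantum products match.

*Step 4: higher genus.* The common quantum product is semisimple over $\overline{\mathcal M}[[Q,\tau]]$. Indeed, putting $Q=\tau=0$ and then $q=0$ gives the algebra of functions on $X^T$.

By Teleman's theorem [35], a semisimple cohomological field theory with flat unit is obtained from its Frobenius algebra by the action of a unique symplectic matrix $R=1+R_1z+\cdots$. For the theory shifted by $\tau$, let $U$ be the frame of normalized idempotents, and let $\Delta_a$ be the diagonal matrix of $a\star$. Up to the sign convention for $z$, the matrix $R$ satisfies
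$$[\Delta_a,R_{j+1}]=(\partial_a+U^{-1}\partial_aU)R_j .$$

Suppose that the matrices $R_j$ of $X$ and $X'$ match over $\overline{\mathcal M}$. The equation determines the off-diagonal part of $R_{j+1}$. The matrix $U^{-1}\partial_aU$ is antisymmetric, so the next equation determines the derivatives of the diagonal part of $R_{j+1}$.

By the divisor equation and the uniqueness of $R$, differentiation along $L$ multiplies the coefficient of $Q^\beta$ by $\langle L,\beta\rangle$. This determines the diagonal terms with $\beta\ne0$. The terms with $\beta=0$ belong to the $R$-matrices of the vertical theories, which match by Step 1. By induction the two matrices $R$ match.

The resulting classes do not depend on the order or the signs of the normalized idempotents. They are therefore Galois invariant, and defined over $\mathcal M$. This proves the theorem for generic numerical values of the equivariant parameters.

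*Step 5: removing the torus.* For homogeneous $a_i$, the coefficients on both sides are polynomials in the equivariant parameters. Their degrees are bounded independently of $k$, since $c_1(X)$ vanishes on vertical curves and $I$ has age one. By interpolation at finitely many generic values, the theorem holds for each coefficient of these polynomials. This gives both the equivariant statement and its non-equivariant limit.

Finally, a smooth projective rational surface is an iterated blow-up of $\mathbb P^2$ or of a Hirzebruch surface. Moving the centers to fixed points deforms it to a toric surface. The Gromov–Witten classes of $X$ and $X'$, the class $D$ and the map $\mathsf C$ are constant under deformation. $\square$

The proof gives meromorphic continuation along the segment. We do not prove that the series are rational in $q$, and the method does not reach irrational surfaces.
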